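# Brauer theory for p-adic reductive groups and endoscopic transfer modulo ℓ

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a reductive group over a $p$-adic field and let $\ell\ne p$ be any prime. We show that the reduction modulo $\ell$ of a representation is determined by the $\ell$-adic limits of its character along the sequences $\gamma^{\ell^{j!}}$. We prove that every mod-$\ell$ representation lifts virtually to characteristic zero once the order of the Weyl group is inverted, and we prove the mod-$\ell$ form of Kazhdan's theorem on elliptic characters. It follows that endoscopic transfer, including transfer between inner forms, preserves congruences and descends to mod-$\ell$ representations.

## 1. Introduction

Let $F$ be a finite extension of $\mathbf Q_p$, with uniformizer $\varpi$ and residue cardinality $q$. Let $E=\overline{\mathbf Q}_\ell$, with ring of integers $\mathcal O$, maximal ideal $\mathfrak m$ and residue field $k$. Fix an isomorphism $E\simeq\mathbf C$.

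Let $G$ be the group of $F$-points of a reductive group. Write $R(G)$ and $R_k(G)$ for the Grothendieck groups of integral $E$-representations and of $k$-representations of finite length. Reduction defines a map $r_\ell:R(G)\to R_k(G)$ [V96].

A *virtual representation* is a finite $E$-linear combination $z$ of irreducible $E$-representations, and $\Theta_z$ is its character. It is *integral* if it lies in $R(G)_E=R(G)\otimes E$. Two such are *congruent* if they have the same image in $R_k(G)_E$. A class is *induced* if it is an $E$-linear combination of representations induced from proper parabolic subgroups.

### Previous results

Mínguez and Sécherre [MS17] proved that the Jacquet–Langlands correspondence between $\mathrm{GL}_n(F)$ and its inner forms preserves congruences, and that the transfer of virtual representations descends to $R_k$. Dat [D12] had constructed this mod-$\ell$ transfer for division algebras. Both works use the classification of mod-$\ell$ representations of general linear groups, which also shows that $r_\ell$ is surjective for these groups [D12, MS14].

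For other groups, the best results I know are these.

* Dat and Vignéras [D12] defined Brauer characters on $\ell$-regular elements that are compact modulo the centre. These values do not determine a representation. Tsai [T] studied local character expansions.
* Ciubotaru–He [CH] and He [He] described the image and kernel of the $k$-valued trace map. This map sees multiplicities only modulo $\ell$.
* Droschl [Dr] lifted the irreducible representations of symplectic, split orthogonal and unramified unitary groups when $\ell$ is banal.
* Mínguez–Sécherre [MS23] studied congruent cuspidal representations of classical groups, for odd $p$. Their transfers to $\mathrm{GL}_N$ have the same mod-$\ell$ supercuspidal support, but need not be congruent.

### New results

In Theorem A the group may be disconnected, with $\nu$ components. Call $\gamma\in G$ *generic* if every positive power of $\gamma$ lying in $G^0$ is strongly regular semisimple. Put $n_j=\ell^{j!}$. All limits and bounds are $\ell$-adic.

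**Theorem A.** *Let $z$ be a virtual representation of $G$.*

1. *It is integral if and only if, for each generic $\gamma$, the numbers $\Theta_z(\gamma^n)$ with $n\geq1$ and $n\equiv1\bmod\nu$ are bounded.*
2. *If $z$ is integral, the limit*
$$\beta_z(\gamma)=\lim_{j\to\infty}\Theta_z(\gamma^{n_j})$$
*exists and is locally constant on the generic set. Moreover $\beta_z=0$ if and only if $r_\ell(z)=0$.*

Now let $G$ be connected, with relative Weyl group $W$.

**Theorem B.** *The map $r_\ell:R(G)\to R_k(G)$ becomes surjective after inverting $|W|$.*

Thus every $x\in R_k(G)_E$ has a *Brauer character* $\beta_x$, computed from any lift, and $\beta_x$ determines $x$.

**Theorem C.** *A class $x\in R_k(G)_E$ is induced if and only if $\beta_x$ vanishes on the generic elliptic elements. If $x$ is a combination of cuspidal representations, this happens only for $x=0$.*

For transfer, either take $\theta=1$, or let $G$ be quasi-split and $\theta$ a pinned automorphism of finite order prime to $\ell$. Put $G^+=G\rtimes\langle\theta\rangle$. Let $H$ be an endoscopic group of $(G,\theta)$, with an embedding ${}^LH\to{}^LG$ and a transfer factor $\Delta$ taking values in $\mathcal O^\times$. For $\theta=1$ these conditions are no real restriction (§7). Let $R_k^{\rm st}(H)$ be the space of $x\in R_k(H)_E$ for which $\beta_x$ is constant on stable classes.

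**Theorem D.**

1. *Endoscopic transfer $\mathrm{Tran}$ carries integral stable virtual representations of $H$ to integral virtual representations of $G^+$, and it preserves congruences.*
2. *Every element of $R_k^{\rm st}(H)$ is the reduction of an integral stable virtual representation.*

*Hence there is a unique linear map $\mathrm{Tran}_k:R_k^{\rm st}(H)\to R_k(G^+)_E$ with $\mathrm{Tran}_k\circ r_\ell=r_\ell\circ\mathrm{Tran}$.*

**Theorem E.** *Let $\theta=1$.*

1. *Let $G^*$ be the quasi-split inner form of $G$. Then $\mathrm{Tran}_k$ maps $R_k^{\rm st}(G^*)$ onto $R_k^{\rm st}(G)$, and is bijective modulo induced classes. Two stable combinations of integral cuspidal representations of $G^*$ are congruent if and only if their transfers are.*
2. *Suppose that the derived group of $G$ is simply connected. Modulo induced classes, $R_k(G)_E$ is the direct sum of the images of the spaces $R_k^{\rm st}(H)$, over the equivalence classes of elliptic endoscopic data.*

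There is no assumption on $p$, and $\ell$ need not be banal.

**What is not proved.** I do not know whether $|W|$ must be inverted in Theorem B. Unlike [MS17], this paper does not treat fields of positive characteristic. For non-cuspidal discrete series of $\mathrm{GL}_n(F)$, the equivalence in [MS17, Theorem 1.1] is finer than Theorem E(1).

## 2. Notation and quoted results

Haar measures give open pro-$p$ subgroups $K$ volumes that are powers of $p$. We write $\mathcal H(G;\cdot)$ and $\mathcal H(G,K;\cdot)$ for Hecke algebras and $e_K$ for the idempotent of $K$. When $p$ is invertible, the commutators span the same submodule as the elements $f-gfg^{-1}$. The quotient is the *cocenter*.

The letter $O$ denotes the ring of integers of a finite extension $L$ of $\mathbf Q_\ell(\sqrt q)$, enlarged as needed. Irreducible representations over $E$ or $k$ are admissible and are defined over a finite extension of $\mathbf Q_\ell$ or $\mathbf F_\ell$ [V96]. "Elliptic" means regular elliptic. Normalized induction and restriction for standard Levi subgroups are written $i_M$ and $r_M$.

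**(F1)** [HC, Cl] Characters are locally integrable functions, locally constant on the regular set. This includes disconnected groups.

In the remaining statements $G$ is connected.

**(F2)** [Ka] A function $f\in\mathcal H(G;E)$ is zero in the cocenter if and only if all characters vanish on it, and if and only if its regular semisimple orbital integrals vanish. All induced characters vanish on $f$ if and only if its non-elliptic regular orbital integrals vanish. A virtual representation is induced if and only if its character vanishes on the elliptic set.

**(F3)** [DHKM, §1] The algebra $\mathcal H(G,K;O)$ is finite over its centre, which is a finitely generated $O$-algebra. Every finitely generated smooth $O[G]$-module is admissible over a noetherian quotient of the Bernstein centre. Second adjointness holds over $O$, and Jacquet functors preserve admissibility over noetherian $\mathbf Z[1/p]$-algebras. An irreducible $E$-representation is integral if and only if its cuspidal support is. In particular, $i_M$ and $r_M$ preserve integrality and commute with $r_\ell$.

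**(F4)** [BDK, §§3, 5] There is an operator
$$\mathsf A=1+\sum_{M\ne G}c_M\,i_Mr_M,\qquad c_M\in\mathbf Z[1/|W|],$$
which kills all induced virtual representations. It is the product of the operators $1-|W(M)|^{-1}i_Mr_M$, where $W(M)=N_G(M)/M$ and larger Levi subgroups are applied first. It preserves cuspidal supports and does not change characters on the elliptic set. Moreover, the virtual representations with a given central character in a given Bernstein component form a finite-dimensional space modulo induced classes.

## 3. The congruence criterion

In this section $G$ may be disconnected.

Generic elements are dense. Indeed, each geometric component contains an element $s$ stabilizing a Borel pair $(B,T)$, and $T^{s,0}$ contains a regular cocharacter. So the condition on each power defines a nonempty Zariski open subset of the component, and Baire's theorem applies.

### Adapted subgroups

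Let $g\in G$. There are $d\ge1$ and an $F$-rational cocharacter $\lambda$ centralized by $g$ such that $g^da^{-1}$ is compact, where $a=\lambda(\varpi)$. One finds $\lambda$ in the Zariski closure of the group generated by the semisimple part of $g$. Let $M$ be the centralizer of $\lambda$, and let $U,\bar U$ be the unipotent groups contracted by $a,a^{-1}$.

Choose a small lattice $\mathfrak L=\mathfrak L_-\oplus\mathfrak L_0\oplus\mathfrak L_+$ in $\operatorname{Lie}\bar U\oplus\operatorname{Lie}M\oplus\operatorname{Lie}U$ such that $[\mathfrak L,\mathfrak L]\subset p^2\mathfrak L$ and
$$\operatorname{Ad}(g^{-1})\mathfrak L_-\subset\mathfrak L_-,\qquad \operatorname{Ad}(g)\mathfrak L_0=\mathfrak L_0,\qquad \operatorname{Ad}(g)\mathfrak L_+\subset\mathfrak L_+.$$
We call $K=\exp\mathfrak L=K_{\bar U}K_MK_U$ *adapted* to $g$, and we call $h=e_Kge_K$ a *basic element*.

Every $\gamma\in g^nK_M$ with $n\ge1$ has the same $M$ and $U$ as $g$. All the normal subgroups $\exp(p^i\mathfrak L)$ of $K$ are adapted to such a $\gamma$.

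**Lemma 3.1.**

1. *The $K$-conjugates of $gK_M$ cover a neighbourhood of $g$. Generic elements are dense in $gK_M$.*
2. *Basic elements span the cocenter over $\mathbf Z[1/p]$.*
3. *Let $V$ have finite length, with unnormalized Jacquet module $V_U$. For $n\geq1$ we have $\Theta_V(h^n)=\operatorname{tr}(g^n\mid V_U^{K_M})$, and $\Theta_V(\gamma)=\Theta_{V_U}(\gamma)$ for generic $\gamma\in g^nK_M$.*

*Proof.* The map $K\times K_M\to G$, $(u,m)\mapsto ugmu^{-1}$, is submersive at $(1,1)$, because $\operatorname{Ad}(g)-1$ is invertible on $\operatorname{Lie}U\oplus\operatorname{Lie}\bar U$. This gives the first assertion. Applying it at each point of $gK_M$, with arbitrarily small subgroups, gives the density.

Let $x$ be near $g$ and let $K'=\exp(p^i\mathfrak L)$. By (1), the coset $xK'$ is conjugate to $\gamma K'$ for some $\gamma\in gK_M$. Since $\gamma e_{K'}=e_{K'}\gamma e_{K'}$ in the cocenter, a partition of unity gives (2).

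Part (3) is Casselman's argument [Ca]. We have $h^n=e_Kg^ne_K$. The map $V^K\to V_U^{K_M}$ is surjective by Jacquet's lemma and carries $h$ to $g$, and $h$ is nilpotent on its kernel. Shrinking $K$ gives the pointwise formula. ∎

### Two algebraic lemmas

Let $f\in\mathcal H(G;\mathcal O)$, and let $\tau$ be a $k$-representation of finite length. Define $b(f;\tau)$ as the sum of the Teichmüller lifts of the nonzero eigenvalues of $\tau(f)$, and extend linearly to $R_k(G)_E$.

For $\alpha\in\mathcal O$, the sequence $\alpha^{n_j}$ tends to the Teichmüller lift of $\alpha\bmod\mathfrak m$. So for integral $z$,
$$\lim_j\Theta_z(f^{n_j})=b(f;r_\ell z).\tag{3.1}$$

**Lemma 3.2.** *If $x\in R_k(G)_E$ and $b(h;x)=0$ for all basic $h$, then $x=0$.*

*Proof.* Otherwise scale $x=\sum a_\tau\tau$ so that the $a_\tau$ lie in $\mathcal O$ but not all in $\mathfrak m$. Since $b(h;\tau)$ reduces to $\operatorname{tr}\tau(h)$, Lemma 3.1(2) gives $\sum\bar a_\tau\operatorname{tr}\tau=0$ on $\mathcal H(G;k)$. This contradicts the linear independence of the traces of simple modules. ∎

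**Lemma 3.3.** *If $\Theta_z$ is bounded on $\mathcal H(G;\mathcal O)$, then $z$ is integral.*

*Proof.* Write $z=\sum c_i\pi_i$ with $c_i\neq 0$ and the $\pi_i$ distinct and defined over $L$. For $K$ open and pro-$p$, the image of $\mathcal H(G,K;O)$ spans $\prod_i\operatorname{End}_L(\pi_i^K)$. The nondegenerate form $\sum c_i\operatorname{tr}(x_iy_i)$ is bounded on this image, so the image is a lattice. Hence any nonzero vector of $\pi_i$ generates an admissible $O[G]$-lattice. ∎

### Proof of Theorem A

Fix $g$ and an adapted $K$. Replacing $(d,\lambda)$ by a multiple, assume that $\nu\mid d$ and $g^d\in aK_M$. Write $z_U=\sum m_\sigma\sigma$ with $\sigma$ irreducible. The central element $a$ of $M$ acts on $\sigma$ by a scalar $\alpha_\sigma$.

*Part 1.* The character of an integral representation takes values in $\mathcal O$, since each value is the trace of a basic element. This gives necessity.

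For sufficiency, let $\gamma\in gK_M$ be generic. Since $\gamma^da^{-1}$ lies in the pro-$p$ group $K_M$, we have
$$\Theta_z(\gamma^{1+dn})=\sum_\sigma m_\sigma\alpha_\sigma^n\,\Theta_\sigma(\gamma)$$
for all $n\geq0$ divisible by a suitable power of $p$. Boundedness and a Vandermonde argument give
$$\sum_{|\alpha_\sigma|>1}m_\sigma\Theta_\sigma(\gamma)=0.$$
Integrating over $gK_M$ with (F1), we obtain
$$\Theta_z(h)=\sum_{|\alpha_\sigma|\le1}m_\sigma\operatorname{tr}(g\mid\sigma^{K_M}).$$
These traces are sums of $d$-th roots of $\alpha_\sigma$, so they lie in $\mathcal O$. The $m_\sigma$ are integer combinations of the coefficients of $z$. Thus $\Theta_z(h)$ is bounded independently of $h$, and Lemmas 3.1(2) and 3.3 apply.

*Part 2.* Now each $\alpha_\sigma$ is a unit, by (F3) applied to $G^0$. Put $J=\langle g\rangle K_M$. Choose characters $\chi_\sigma:J/K_M\to1+\mathfrak m$ such that $\alpha_\sigma\chi_\sigma(a)^{-1}$ is a root of unity. If $a=1$, take $\chi_\sigma=1$. Otherwise $J/K_M\simeq\mathbf Z$, and $\chi_\sigma$ exists because $1+\mathfrak m$ is divisible.

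The representations $\sigma|_J\otimes\chi_\sigma^{-1}$ factor through a compact quotient $\bar J=J/\langle a^c\rangle$, with $c\geq1$. Define a function on $\bar J$ by
$$\Theta^\flat=\sum_\sigma m_\sigma\chi_\sigma^{-1}\Theta_\sigma.$$

Let $\gamma\in g^nK_M$ be generic, with $n\geq1$. Its image factors as $\bar\gamma=\bar\gamma_\ell\bar\gamma_{\ell'}$, where $\bar\gamma_\ell$ has finite $\ell$-power order and $\bar\gamma^{n_j}\to\bar\gamma_{\ell'}$. A lift $\gamma'$ of $\bar\gamma_{\ell'}$ satisfies $\gamma'^i\in\gamma^i\langle a\rangle$ for some $i\geq1$, so it is regular in $M$. Since $\chi_\sigma(\gamma)^{n_j}\to1$, Lemma 3.1(3) gives
$$\beta_z(\gamma)=\Theta^\flat(\bar\gamma_{\ell'}).\tag{3.2}$$
With Lemma 3.1(1), this proves existence and local constancy.

In the same way, for $K'=\exp(p^i\mathfrak L)$, equation (3.1) gives
$$b(e_{K'}ge_{K'};r_\ell z)=\text{the average of }\Theta^\flat\text{ on }\bar g_{\ell'}K'_M.\tag{3.3}$$
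If $g$ is generic and $K'$ is small, the right side is $\beta_z(g)$. So $r_\ell z=0$ implies $\beta_z=0$.

Conversely, suppose that $\beta_z=0$, and let $g$ be arbitrary. For large $j$, the coset $g^{n_j}K_M$ maps onto $\bar g_{\ell'}K_M$. Every element of the latter has trivial $\ell$-part, since $K_M$ is normal and pro-$p$. By (3.2), $\Theta^\flat$ vanishes on a dense subset of the regular part of this coset. By (F1) and (3.3), $b(h;r_\ell z)=0$. Lemma 3.2 gives $r_\ell z=0$. ∎

## 4. Lifting with rational coefficients

From now on $G$ is connected. The next statement is essentially due to Vignéras [V99]. We include a proof.

**Proposition 4.1.** *The cocenter of $\mathcal H(G;O)$ is torsion-free.*

*Proof.* For a locally closed invariant subset $X\subset G$, let $I(X)\subset C_c^\infty(X,O)$ be spanned by the differences of conjugate functions.

First let $X$ be the conjugacy class of $x$. Modulo $I(X)$, the module $C_c^\infty(X,O)$ is generated by the characteristic functions of the orbits $K\cdot x$, for $K$ open and pro-$p$. Passing to an open normal subgroup of $K$ changes this generator by a power of $p$, so each of them generates the quotient. Hence $I(X)$ is exactly the kernel of the invariant integral.

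Now suppose that a nonzero multiple of $f$ lies in $I(G)$. All orbital integrals converge [R], and they vanish on $f$. Let $c:G\to F^n$ be the characteristic polynomial in a faithful representation. Each fibre $X=c^{-1}(y)$ is a finite union of conjugacy classes.

Choose a class closed in $X$. By the preceding paragraph, we can subtract an element of $I(X)$ from $f|_X$ to make it vanish on this class. The result is compactly supported in the complement, and its orbital integrals still vanish. Repeating gives $f|_X\in I(X)$.

So some $f_y\in I(G)$ agrees with $f$ on $X$. By compactness of supports, it agrees with $f$ on $c^{-1}(\Omega)$ for a compact open neighbourhood $\Omega$ of $y$. Multiplication by $1_{c^{-1}(\Omega)}$ preserves $I(G)$. Covering $c(\operatorname{supp}f)$ by finitely many disjoint such sets gives $f\in I(G)$. ∎

**Proposition 4.2.** *The map $r_\ell\otimes\mathbf Q$ is surjective.*

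The proof adapts arguments of Hattori [Ha] and Geck–Rouquier [GR] for orders. A similar use of Krull's theorem, over a field, appears in [He].

*Proof.* Let $\tau$ be an irreducible $k$-representation. By the depth decomposition [D09, Appendix], $\tau$ lies in a direct factor of the category of smooth $O[G]$-modules which has a finitely generated projective generator. Let $\varepsilon$ be the central idempotent of this factor.

For small $K$, the factor is equivalent to the category of modules over $B=\varepsilon\mathcal H(G,K;O)$. By Morita invariance, $B/[B,B]$ is a direct summand of the cocenter. It is therefore torsion-free.

By (F3), $B$ is finite over its finitely generated centre $Z$. Let $\hat Z$ be the completion of $Z$ at the annihilator of $\tau$, and put $\hat B=B\otimes_Z\hat Z$. Enlarging $O$, assume that the simple $\hat B$-modules $\tau_1,\dots,\tau_s$ are absolutely simple. Lift idempotents to obtain $e_i\in\hat B$ with $\dim e_i\tau_j=\delta_{ij}$.

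Let $V$ be a $\hat B[1/\ell]$-module of finite dimension over $L$. The image of $\hat Z$ in $\operatorname{End}V$ is torsion-free, of finite rank and $\ell$-adically separated, so it is finite over $O$. Thus $V$ has a stable lattice. It corresponds to an integral representation of $G$, and its reduction is $\sum_i\dim(e_iV)\,\tau_i$. It suffices to show that these vectors span $\mathbf Q^s$.

Suppose they do not. Then there are integers $a_i$, not all divisible by $\ell$, with $\sum a_i\dim e_iV=0$ for every $V$. Let $u$ be the class of $\sum a_ie_i$ in
$$C=\hat B/[\hat B,\hat B]=(B/[B,B])\otimes_Z\hat Z.$$
This is a finite $\hat Z$-module. By flatness it has no $\ell$-torsion.

Let $\mathfrak n$ be a maximal ideal of $\hat Z[1/\ell]$. Its residue field is finite over $L$, so $B'=\hat B[1/\ell]/\mathfrak n^t\hat B[1/\ell]$ is finite-dimensional for every $t$. The projective modules
$$\bigoplus_{a_i>0}(B'e_i)^{a_i}\qquad\text{and}\qquad\bigoplus_{a_i<0}(B'e_i)^{-a_i}$$
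have Hom spaces of equal dimension into every simple module. They are therefore isomorphic. It follows that $u$ vanishes in $B'/[B',B']=C[1/\ell]/\mathfrak n^tC[1/\ell]$.

By Krull's intersection theorem, $u=0$ in $C[1/\ell]$, and hence in $C$. Taking the trace on $\tau_i$ gives $\ell\mid a_i$ for every $i$, a contradiction. ∎

The Brauer character $\beta_x$ is now defined for every $x\in R_k(G)_E$.

## 5. Elliptic theory modulo ℓ

Let $\Lambda$ be a discrete, torsion-free, cocompact subgroup of the split centre $A_G$, and put $\Gamma=G/\Lambda$. This group has compact centre. Statements (F2) and (F4) apply to it, by decomposing according to central characters.

Any integral virtual representation can be made to factor through such a $\Gamma$ without changing its reduction. To do this, twist its constituents by unramified characters with values in $1+\mathfrak m$ so that their central characters have finite order, and then shrink $\Lambda$.

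By Lemma 3.1(1), the set $\Gamma_c$ of compact elements is open and closed. It contains the elliptic elements. Call $\gamma\in\Gamma_c$ *$\ell$-regular* if $\gamma_\ell=1$, and *$\ell$-singular* otherwise. Both conditions are open.

If $z$ is integral and factors through $\Gamma$, and $\gamma$ is generic and elliptic, then
$$\beta_z(\gamma)=\Theta_z(\gamma_{\ell'}).\tag{5.1}$$
For elliptic $\gamma$, put $\mathrm{Orb}_\gamma(f)=\int_\Gamma f(x^{-1}\gamma x)\,dx$. The map $x\mapsto x^{-1}\gamma x$ is proper.

The following lemma is the main tool of §§5–6. It adapts the cyclic-word counting used by Zalesskii and Bass for idempotents in group rings.

**Lemma 5.1.** *Let $t\in\Gamma$ have $\ell$-power order and normalize an open pro-$p$ subgroup $K$. Let $\varphi$ be a square matrix over $\mathcal H(\Gamma,K;\mathcal O)$ whose entries commute with $t$. Let $\gamma$ be elliptic, and suppose that exactly one of $t$ and $\gamma_\ell$ is trivial. Then for every power $N$ of $\ell$,*
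$$\mathrm{Orb}_\gamma\big(\operatorname{tr}(\varphi^N)\,t\big)\in N\mathcal O.$$

*Proof.* Let $\varphi$ have size $n$, and put $X=\Gamma/K\times\{1,\dots,n\}$. Define
$$w\big((x,i),(y,j)\big)=\operatorname{vol}(K)\,\varphi_{ij}(x^{-1}y),\qquad s(x,i)=(\gamma xt^{-1},i).$$
The permutation $s$ of $X$ preserves $w$.

Expand the convolution. The orbital integral becomes the sum of the weights $\prod_{i=0}^{N-1}w(x_i,x_{i+1})$ over all sequences $(x_i)_{i\in\mathbf Z}$ in $X$ with $x_{i+N}=s(x_i)$. By properness, only finitely many sequences have nonzero weight. The shift permutes them and preserves their weights.

Suppose that a shift orbit has size not divisible by $N$. Then its size divides $Nn'$ for some $n'$ prime to $\ell$, so $s^{n'}(x_0)=x_0$. This says that $\gamma^{n'}$ is conjugate to an element of $t^{n'}K$. But such an element is $\ell$-regular exactly when $t=1$, contradicting the hypothesis. So every orbit has size divisible by $N$. ∎

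**Lemma 5.2.** *For $f\in\mathcal H(\Gamma;\mathcal O)$ there are square matrices $\varphi_M$ over $\mathcal H(\Gamma;\mathcal O)$ such that the functions*
$$f_n=f^n+\sum_Mc_M\operatorname{tr}(\varphi_M^n)$$
*satisfy $\Theta_\pi(f_n)=\Theta_{\mathsf A\pi}(f^n)$ for all $\pi$ and all $n\ge1$. The non-elliptic regular orbital integrals of $f_n$ vanish.*

*Proof.* Lift $f$ to $\mathcal H(G,K;O)$. By Frobenius reciprocity and second adjointness, the functor $V\mapsto(i_Mr_MV)^K$ on smooth $O[G]$-modules is representable. It is exact and commutes with direct sums, so the representing module is finitely generated and projective. The functor is therefore a direct summand of $V\mapsto(V^{K'})^m$ for some $K'$ and $m$.

The action of $f$, extended by zero on a complement, is a natural endomorphism of the latter functor. It is thus a matrix over $\mathcal H(G,K';O)$. Its image over $\Gamma$ is the required $\varphi_M$. The last assertion follows from (F2), because $\mathsf A$ kills induced classes. ∎

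We record a consequence which includes the known integrality of discrete series.

**Lemma 5.3.** *Let $\pi$ be irreducible, with integral central character and with $\Theta_\pi$ not identically zero on the elliptic set. Then every irreducible representation with the same cuspidal support as $\pi$ is integral.*

*Proof.* After an integral unramified twist, $\pi$ factors through $\Gamma$. For $f\in\mathcal H(\Gamma;\mathcal O)$, Lemma 5.2 and the Weyl integration formula give
$$\Theta_{\mathsf A\pi}(f)=\Theta_\pi(1_{\Gamma_c}f_1).$$
Up to a fixed denominator, $1_{\Gamma_c}f_1$ is an $\mathcal O$-combination of functions $ge_K$, with $g$ compact and normalizing $K$. Their traces are sums of roots of unity. By Lemma 3.3, $\mathsf A\pi$ is integral. It is nonzero and has the cuspidal support of $\pi$, so (F3) applies. ∎

**Proposition 5.4.** *If $x\in R_k(G)_E$ and $\beta_x$ vanishes on the generic elliptic set, then $\mathsf Ax=0$.*

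*Proof.* Lift $x$ to an integral virtual representation $z$ of some $\Gamma$. By (5.1) and density, $\Theta_z$ vanishes on the $\ell$-regular elliptic elements.

Let $h$ be basic, and apply Lemma 5.2 to its image $f$ in $\mathcal H(\Gamma;\mathcal O)$. The linear forms $\pi\mapsto\Theta_\pi(f_n)$ kill induced classes. They are supported on finitely many Bernstein components, independently of $n$. By (F2) and (F4), the $f_n$ span a finite-dimensional subspace $\mathcal V$ of the cocenter over $E$.

Consider the forms $\mathrm{Orb}_\gamma$ on $\mathcal V$, for $\gamma$ elliptic and $\ell$-singular. By the Weyl integration formula, $\Theta_z$ vanishes on their common kernel. Hence $\Theta_z|_{\mathcal V}$ is a finite linear combination of them.

For each such $\gamma$, Lemma 5.1 with $t=1$ gives $\mathrm{Orb}_\gamma(f_{n_j})\to0$. Therefore
$$b(h;\mathsf Ax)=\lim_j\Theta_{\mathsf Az}(h^{n_j})=\lim_j\Theta_z(f_{n_j})=0.$$
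Lemma 3.2 completes the proof. ∎

**Proof of Theorem C.** If $\beta_x$ vanishes on the generic elliptic set, then $x=-\sum c_Mi_Mr_Mx$. This is induced, and it is zero if $x$ is a combination of cuspidal representations. Conversely, Proposition 4.2 for Levi subgroups shows that an induced class has an induced lift. The character of that lift vanishes on the elliptic set. ∎

## 6. The denominators: proof of Theorem B

**Lemma 6.1.** *Let $f\in\mathcal H(\Gamma;E)$ be supported on $\ell$-singular elements. There is a function $f^{\mathsf A}$ such that $\Theta_\pi(f^{\mathsf A})=\Theta_{\mathsf A\pi}(f)$ for all $\pi$, and $\mathrm{Orb}_\gamma(f^{\mathsf A})=0$ for all $\ell$-regular elliptic $\gamma$.*

*Proof.* It suffices to treat $i_Mr_M$ in place of $\mathsf A$. Let $MU$ be the standard parabolic subgroup. Choose a cocharacter $\lambda$ with centralizer $M$ such that $a=\lambda(\varpi)$ contracts $U$.

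We have $\Theta_{i_M\sigma}(f)=\Theta_\sigma(f_M)$, where $f_M$ is the constant term. Since $U$ is a union of pro-$p$ groups, $f_M$ is supported on the $\ell$-singular compact elements of $M/\Lambda$. It is thus a combination of functions $me_{K_M}$, where $m$ is $\ell$-singular and $K$ is adapted to $a$ and normalized by $m$. So it suffices to represent the form $\pi\mapsto\operatorname{tr}(m\mid\pi_U^{K_M})$.

Put $T=e_Kae_K$ and $V=\mathcal H(G;O)e_K$. The module $V_U^{K_M}$ is the localization of $V^K$ at $T$. By (F3), both are finite over a noetherian ring of central operators. This gives Bernstein's stabilization:
$$V^K=\ker T^n\oplus\operatorname{im}T^n\qquad(n\gg0).$$
The projection onto the image is left multiplication by an idempotent $\eta\in\mathcal H(G,K;O)$. Since $m$ commutes with $T$, it commutes with $\eta$. For admissible $\pi$, the space $\eta\pi$ is the part of $\pi^K$ on which $T$ is invertible. Hence
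$$\operatorname{tr}(m\mid\pi_U^{K_M})=\Theta_\pi(m\eta).$$

Over $\Gamma$ we have $m\eta=(m_{\ell'}\eta)^{n_j}m_\ell$ for large $j$. By Lemma 5.1 with $t=m_\ell\neq1$, the number $\mathrm{Orb}_\gamma(m\eta)$ lies in $n_j\mathcal O$ for all large $j$. It is therefore zero. ∎

We need two more facts. Let $\langle z,z'\rangle$ be the usual elliptic pairing, the integral of $\Theta_z(\gamma^{-1})\Theta_{z'}(\gamma)$ over the elliptic classes of $\Gamma$.

**(F5)** [SS, III.4] Let $\mathfrak f$ run over representatives of the orbits of facets in the reduced building. Let $\Gamma_{\mathfrak f}$ be the stabilizer and $\mathrm{sgn}_{\mathfrak f}$ its orientation character. For a virtual representation $z$ of $\Gamma$, take the Schneider–Stuhler pro-$p$ subgroups $U_{\mathfrak f}$ of sufficiently high level. Let $\chi_{\mathfrak f}$ be the character of $\Gamma_{\mathfrak f}$ on $z^{U_{\mathfrak f}}$, extended by zero, and put
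$$\mathrm{EP}_z(g)=\sum_{\mathfrak f}\frac{(-1)^{\dim\mathfrak f}}{\operatorname{vol}\Gamma_{\mathfrak f}}\,\mathrm{sgn}_{\mathfrak f}(g)\,\chi_{\mathfrak f}(g^{-1}).$$
Then $\mathrm{Orb}_\gamma(\mathrm{EP}_z)=\Theta_z(\gamma^{-1})$ for elliptic $\gamma$, and $\Theta_\pi(\mathrm{EP}_z)=\langle z,\pi\rangle$ for all $\pi$.

**(F6)** [A93, §§2, 6] Let $\sigma$ be a discrete series representation of a Levi subgroup $M$, trivial on $\Lambda$. The constituents $\pi_\psi$ of $i_M\sigma$ are indexed by the irreducible projective characters $\psi$, for a fixed cocycle, of the $R$-group $R_\sigma$. This group is a subquotient of $W$. Extend the notation $\pi_\psi$ linearly, and put $D(r)=\det(1-r\mid\mathfrak a_M/\mathfrak a_G)$. Then
$$\langle\pi_\psi,\pi_{\psi'}\rangle=|R_\sigma|^{-1}\sum_{r\in R_\sigma}D(r)\,\psi(r^{-1})\,\psi'(r).$$
Non-conjugate pairs $(M,\sigma)$ give orthogonal families.

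Put $S=\mathbf Z[1/|W|]$.

**Lemma 6.2.** *Let $\Phi$ be a linear form on the virtual representations of $\Gamma$. Suppose that it kills induced classes, is $S$-valued on irreducibles, and is supported on finitely many Bernstein components. Then $\Phi=\langle z,\cdot\rangle$ for some $z\in R(G)\otimes S$ factoring through $\Gamma$.*

*Proof.* For each $(M,\sigma)$, put $\phi=\sum_\psi\Phi(\pi_\psi)\psi$, summed over the irreducible $\psi$.

If $\psi'$ vanishes wherever $D\ne0$, then $\pi_{\psi'}$ has zero elliptic character by (F6), so $\Phi(\pi_{\psi'})=0$ by (F2). Hence $\phi$ is supported where $D\neq0$. By (F4) and orthogonality, only finitely many classes $(M,\sigma)$ have $\phi\ne0$.

Let $D'$ equal $1/D$ where $D\neq0$, and $0$ elsewhere. A nonzero $D(r)$ is a product of values at $1$ of cyclotomic polynomials, so it divides a power of the order of $r$. Also $D(r^i)=D(r)$ for $i$ prime to $|R_\sigma|$. So the inner products of $D'$ with irreducible characters are rational and integral over $S$, and therefore lie in $S$.

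Thus $D'\phi$ is an $S$-combination of projective characters. Put $z=\sum_{(M,\sigma)}\pi_{D'\phi}$. It is integral by Lemma 5.3. By (F6), $\langle z,\cdot\rangle$ agrees with $\Phi$ on tempered representations. These span modulo induced classes, by the Langlands classification. ∎

**Proof of Theorem B.** We argue by induction on the semisimple $F$-rank. Let $\tau$ be an irreducible $k$-representation. By Proposition 4.2, $\tau=r_\ell(y)$ for some $y\in R(G)\otimes\mathbf Q$, which we may take to factor through $\Gamma$.

Consider the characters $\chi_{\mathfrak f}$ in $\mathrm{EP}_y$. On the $\ell$-regular elements of the finite group $\Gamma_{\mathfrak f}/U_{\mathfrak f}$, the function $\chi_{\mathfrak f}$ is the Brauer character of $\tau^{U_{\mathfrak f}}$. By Brauer's theorem for finite groups, it agrees there with a $\mathbf Z$-combination $\chi'_{\mathfrak f}$ of ordinary characters.

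Define $f$ by the formula for $\mathrm{EP}_y$, with $\chi'_{\mathfrak f}$ in place of $\chi_{\mathfrak f}$. Then $f$ has integer trace on every irreducible representation, and $f-\mathrm{EP}_y$ is supported on $\ell$-singular elements.

By Lemma 6.2 there is $z\in R(G)\otimes S$ with $\Theta_{\mathsf A\pi}(f)=\langle z,\pi\rangle$ for all $\pi$. Since $\langle y,\mathsf A\pi\rangle=\langle y,\pi\rangle$, we get
$$\Theta_{\mathsf A\pi}(f-\mathrm{EP}_y)=\Theta_\pi(\mathrm{EP}_{z-y})\qquad\text{for all }\pi.$$
By Lemma 6.1, (F2) and (F5), $\Theta_{z-y}$ vanishes on the $\ell$-regular elliptic elements.

Put $x=r_\ell(z)-\tau\in R_k(G)\otimes S$. By (5.1) and Proposition 5.4,
$$x=-\sum_{M\neq G}c_M\,i_M(r_Mx).$$
By induction, each $r_Mx$ lifts to $R(M)\otimes S$. Since $c_M\in S$, the class $x$ lifts to $R(G)\otimes S$, and so does $\tau$. ∎

## 7. Transfer

### Normalization and quoted results

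For $\theta=1$, an embedding ${}^LH\to{}^LG$ exists when the derived group of $G$ is simply connected. The general case reduces to this one by a $z$-extension [LS, §4.4].

On the Weil group of a large finite extension of $F$, the embedding is given by a homomorphism into $Z(\hat H)$. This homomorphism sends a suitable power of Frobenius into the identity component of the Galois invariants. So after an unramified twist, the embedding comes from finite Galois forms of the $L$-groups. With $\chi$-data of finite order, the relative transfer factors of [LS], without $\Delta_{IV}$, are then roots of unity. Thus $\Delta$ can always be taken $\mathcal O^\times$-valued. For $H=G^*$ we take $\Delta=1$.

We use the following results. They rest on the fundamental lemma and smooth transfer, proved by Ngô and Waldspurger.

**(F7)** [A96, Theorem 6.2], [MW, Chapter XI]. For a stable virtual representation $z$ of $H$, there is a virtual representation $\mathrm{Tran}\,z$ of $G^+$ whose character is zero outside $G\theta$ and satisfies
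$$\Theta_{\mathrm{Tran}\,z}(\delta)=\sum_\gamma\Delta(\gamma,\delta)\,J(\gamma,\delta)\,\Theta_z(\gamma)\tag{7.1}$$
for strongly regular $\delta\in G\theta$. Here $\gamma$ runs over the stable classes of norms of $\delta$ [KS]. The factor $J$ is a ratio of Weyl discriminants, which is a power of $\sqrt q$, times a constant depending only on the centralizers. Parabolic induction preserves stability and commutes with transfer; this is how the general statement follows from the elliptic one.

**(F8)** [A96, Proposition 3.5 and Theorems 6.1, 6.2]. Let $\theta=1$ and let $z$ be a virtual representation of $G$. On the elliptic set, the average of $\Theta_z$ over stable classes equals $\Theta_{\mathrm{Tran}\,z_*}$ for some stable $z_*$ on $G^*$. If the derived group is simply connected, then $\Theta_z=\sum_H\Theta_{\mathrm{Tran}\,z_H}$ on the elliptic set, with $H$ elliptic and $z_H$ stable. All these classes can be taken in the span of the unramified twists of Arthur's elliptic tempered characters.

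**Lemma 7.1.** *If $z$ is integral in (F8), then $z_*$ and the $z_H$ can be chosen integral.*

*Proof.* For elliptic $H$ we have $A_H=A_G$. Transfer respects the decomposition by characters of this torus, up to the unit-valued character by which $\Delta$ transforms. So we may discard the components with non-integral central character. Each remaining twisted elliptic tempered character is nonzero on the elliptic set, and its constituents share one cuspidal support. Lemma 5.3 applies. ∎

**Lemma 7.2.** *Let $\delta\in G\theta$ be generic, and let $n\geq1$ be congruent to $1$ modulo the order of $\theta$. The norms of $\delta$ are generic, and $\gamma\mapsto\gamma^n$ is a bijection from the stable classes of norms of $\delta$ to those of $\delta^n$.*

*Proof.* Let $\Omega$ and $\Omega_H$ be the absolute Weyl groups. Over $\bar F$, the element $\delta$ is conjugate to $t\theta$ with $t\in T^{\theta,0}$, and then $\delta^n$ is conjugate to $t^n\theta$. Identify a maximal torus of $H$ with the coinvariants $T_\theta$, so that $\Omega_H\subset\Omega^\theta$. Let $\bar t$ be the image of $t$ under the isogeny $T^{\theta,0}\to T_\theta$.

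An element of $\Omega^\theta$ fixing a power of $\bar t$ also fixes a power of $t$. It is therefore trivial, since $\delta$ is generic. Hence the geometric classes of $H$ corresponding to $\delta^n$ are those of the elements $w(\bar t)^n$, for $w\in\Omega_H\backslash\Omega^\theta$, and these classes are distinct and generic.

So the $n$-th power map is a Galois-equivariant bijection between the two sets of geometric classes. Finally, a strongly regular class defined over $F$ in the quasi-split group $H$ has $F$-points, and they form one stable class [Ko82]. ∎

**Proof of Theorem D(1).** Let $z$ be stable and integral. For $\delta$ and $n$ as in Lemma 7.2,
$$\Theta_{\mathrm{Tran}\,z}(\delta^n)=\sum_\gamma\Delta(\gamma^n,\delta^n)\,J(\gamma^n,\delta^n)\,\Theta_z(\gamma^n).\tag{7.2}$$
The index set is finite and independent of $n$. The centralizers do not depend on $n$, so the coefficients $\Delta J$ are bounded. By Theorem A(1), $\mathrm{Tran}\,z$ is integral.

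Since $\theta$ has order prime to $\ell$, we may take $n=n_j$ for large $j$. If $r_\ell z=0$, each $\Theta_z(\gamma^{n_j})$ tends to zero. So $\beta_{\mathrm{Tran}\,z}$ vanishes on $G\theta$, and it vanishes trivially on the other cosets. Theorem A(2) gives $r_\ell(\mathrm{Tran}\,z)=0$. ∎

Theorem D(2) is the quasi-split case of the next proposition.

**Proposition 7.3.** *Every $x\in R_k^{\rm st}(G)$ equals $r_\ell(\mathrm{Tran}\,z_*)$ for some integral stable virtual representation $z_*$ of $G^*$.*

*Proof.* Let $\mathcal F^i\subset R_k(G)_E$ be spanned by the classes induced from Levi subgroups $M$ with $\dim A_M/A_G\ge i$. Then $\mathcal F^0$ is the whole space and $\mathcal F^i=0$ for large $i$. Classes of the required form are stable. So it suffices to show that a stable $x\in\mathcal F^i$ has the required form modulo $\mathcal F^{i+1}$.

By Proposition 4.2, $x$ has a lift
$$z=\sum_Mi_M(y_M)+z'.$$
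Here $M$ runs over representatives of the conjugacy classes of Levi subgroups with $\dim A_M/A_G=i$, the $y_M$ are integral, and $z'$ is induced from Levi subgroups of smaller semisimple rank. By averaging, we may assume that $y_M$ is $W(M)$-invariant.

Let $\gamma\in M$ be generic in $G$ and elliptic in $M$. The formula for induced characters gives
$$\Theta_z(\gamma^n)=|W(M)|\;|D_M(\gamma^n)/D_G(\gamma^n)|_F^{1/2}\;\Theta_{y_M}(\gamma^n).$$
The discriminant factor is an $\ell$-adic unit and is constant on stable classes. Since $\beta_x$ is stable, $\beta_{y_M}$ is constant on the stable class of $\gamma$ in $M$. By local constancy and density, the same holds for every generic elliptic element of $M$.

By (F8) and Lemma 7.1, there is an integral $y'_M$, transferred from an integral stable class on $M^*$, whose elliptic character is the stable average of $\Theta_{y_M}$. For generic $\gamma$, taking $n$-th powers identifies the conjugacy classes in the stable classes of $\gamma$ and $\gamma^n$. So averaging commutes with the limit defining $\beta$, and $\beta_{y'_M}=\beta_{y_M}$ on the generic elliptic set.

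By Theorem C, $r_\ell(y_M-y'_M)$ is induced. Hence $x-r_\ell(\sum_Mi_My'_M)\in\mathcal F^{i+1}$. Since induction commutes with transfer, this is what was needed. ∎

**Proof of Theorem E.** (1) Surjectivity is Proposition 7.3. By (7.2), $\beta_{\mathrm{Tran}_kx}(\delta)=\beta_x(\gamma)$ for corresponding generic elements. The strongly regular elliptic stable classes of $G$ and $G^*$ correspond bijectively [Ko86, §10]. By Theorem C, $x$ is induced if and only if $\mathrm{Tran}_kx$ is.

Reductions of cuspidal representations are cuspidal. So the last assertion follows from the last assertion of Theorem C.

(2) The images span, by Proposition 4.2, (F8), Lemma 7.1 and Theorem C.

For directness, let $\delta$ be generic and elliptic, with centralizer $T$. The conjugacy classes in its stable class form a torsor under the finite abelian group $\ker(H^1(F,T)\to H^1(F,G))$. Each term of (7.1) transforms by a character $\kappa$ of this group. The pair $(T,\kappa)$ determines the equivalence class of the endoscopic datum [LS], [Ko86, §9].

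The power map identifies the torsors for $\delta$ and $\delta^n$ equivariantly. Passing to the limit, the Brauer characters of transfers from inequivalent data involve disjoint sets of characters $\kappa$. So if $\sum_H\mathrm{Tran}_kx_H$ is induced, each summand has zero Brauer character on the generic elliptic set. By Theorem C, each summand is induced. ∎

## 8. Two examples

**Inner forms of $\mathrm{GL}_n$.** Here every virtual representation is stable, and $\mathrm{Tran}$ is Badulescu's Langlands–Jacquet map up to sign. It has integer coefficients, and $r_\ell$ is surjective over $\mathbf Z$ for $\mathrm{GL}_n(F)$. So Theorem D(1) recovers [MS17, Theorem 1.16] for $p$-adic $F$.

The words "modulo induced classes" cannot be removed from Theorem E(1), even for combinations of discrete series. Let $\ell$ be an odd prime dividing $q+1$, and let $\eta$ be the unramified quadratic character. Let $\pi$ be a depth-zero cuspidal representation of $\mathrm{PGL}_2(F)$ attached to a character of order $\ell$. The transfer of $\mathrm{St}+\mathrm{St}\otimes\eta-\pi$ to the quaternion algebra reduces to zero. The class itself does not, since its Jacquet module has nonzero reduction.

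**Classical groups.** Let $H$ be split $\mathrm{SO}_{2n+1}$ or $\mathrm{Sp}_{2n}$, and let $N=2n$ or $2n+1$ respectively. Let $\Sigma$ be the sum of the members of a tempered $L$-packet of $H$. In [A13, Theorem 2.2.1], its transfer $\pi$ to $\mathrm{GL}_N(F)$ is characterized by
$$\mathrm{Tran}\,\Sigma=\tfrac12(\pi^+-\pi^-),$$
where $\pi^\pm$ are the two extensions of $\pi$ to $\mathrm{GL}_N(F)\rtimes\langle\theta\rangle$. For odd $\ell$, Theorem D shows that congruent packet sums have congruent *twisted* transfers, although by [MS23] ordinary transfers need not preserve congruences.

**Corollary 8.1.** *Let $\ell$ be odd. Let $\Sigma_1,\Sigma_2$ be tempered packet sums whose transfers $\pi_1,\pi_2$ are integral with irreducible reductions; this holds for integral cuspidal $\pi_i$. Then the $\Sigma_i$ are integral, and they are congruent if and only if the $\pi_i$ are.*

*Proof.* For these endoscopic data $\Delta=1$, the sum (7.1) has one term, and every generic element of $H$ is the norm of a generic element, by Hilbert's Theorem 90 (see [Wa]). So the proof of Theorem D(1) can be run in both directions. The $\Sigma_i$ are therefore integral, and a combination of them reduces to zero exactly when its transfer does.

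If $r_\ell\Sigma_1=r_\ell\Sigma_2$, then $r_\ell(\pi_1^+-\pi_1^-)=r_\ell(\pi_2^+-\pi_2^-)$. As $\ell$ is odd, each side is a difference of two distinct irreducible representations. Restricting to $\mathrm{GL}_N(F)$ the one with positive coefficient gives $r_\ell\pi_1=r_\ell\pi_2$.

Conversely, suppose that $r_\ell\pi_1=r_\ell\pi_2$. This irreducible representation has exactly two extensions, so the two differences agree up to sign. Hence $r_\ell\Sigma_1=\pm r_\ell\Sigma_2$. Both classes are effective and nonzero, so the sign is $+$. ∎
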